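# On the long time behaviour of the thin film equation with Navier slip

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the one-dimensional thin film equation with zero contact angle and mobility $u^2+\kappa u^3$, $\kappa\ge0$. We prove that every strong solution of finite mass approaches the self-similar solution with the same mass of the equation with mobility $u^2$. Under a moment condition we obtain an algebraic rate. For $\kappa=0$ we also show that the self-similar solution is the only one that starts from a Dirac mass. To our knowledge, such results were available only for linear mobility. The proof identifies the profile as the solution of an obstacle problem whose energy decreases along the rescaled flow.

## 1. Introduction

The subject of this paper is the behaviour for large times of nonnegative solutions to
$$
u_t+\big(f(u)\,u_{xxx}\big)_x=0\quad\text{in }\mathbb R\times(0,\infty),\qquad f(u)=u^2+\kappa u^3,\quad\kappa\ge0. \tag{1.1}
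$$
Here $u$ is the height of a viscous film spreading under surface tension. The quadratic term in $f$ comes from the Navier slip condition on the substrate, and it dominates once the film is thin. We consider solutions with zero contact angle, whose theory goes back to [BF, BBD, BP].

For $f(u)=u^n$, $0<n<3$, Bernis, Peletier and Williams [BPW] constructed compactly supported self-similar solutions. When $n=2$ they read
$$
U(x,t)=\frac1R\,V\Big(\frac xR\Big),\qquad R=(6t)^{1/6},\qquad V(z)V'''(z)=z\ \text{ in }(-1,1), \tag{1.2}
$$
where $V\in C^1(\mathbb R)$ is even, positive in $(-1,1)$ and zero elsewhere. If $M_0=\int V$, the solution of mass $M=\lambda M_0$ is $U_M(x,t)=\lambda U(x,\lambda^2t)$.

Whether these solutions attract all the others is a long-standing question. For $n=1$ the profile is explicit, and convergence was proved by Carrillo and Toscani [CT]. See [CU, MMS, Gn, Se] for refinements and higher dimensions, and [GI] for a model with gravity. For $n\neq1$ there is numerical evidence of linear stability [BW]. There are also estimates of the spreading rate [B1, Fi, GO] and, for $n=2$, a well-posedness theory near travelling waves [GGKO]. These results do not determine the asymptotic shape, and we know of no proof of convergence for any $n\ne1$.

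Our aim is to answer the question for Navier slip. Theorem 5.3 states that every strong solution of (1.1) with mass $M$ satisfies
$$
\|u(t)-U_M(t)\|_{L^1}+t^{1/6}\|u(t)-U_M(t)\|_{L^\infty}\to0\qquad\text{as }t\to\infty .
$$
No smallness, symmetry or connectedness of the support is assumed.

We start from the approach of Segatti and Vázquez [SV] to the fractional thin film equation with linear mobility. They obtain the profile from an obstacle problem, minimizing the energy plus the second moment among nonnegative functions. A Pohozaev identity then balances the two terms, so that their sum decreases in self-similar variables. In the local case this functional appears in [CU, MMS].

The profile (1.2) does not minimize that functional, so the second moment has to be replaced. To this end we use the Pohozaev identity $\int xuu_{xxx}=\frac32\int u_x^2$ in its local form,
$$
uu_{xxx}=S_x,\qquad S=uu_{xx}-\tfrac12u_x^2 .
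$$
For $V$ the stress $S$ equals $-a$, where $a(z)=(1-z^2)/2$. Given $u$ of mass $M_0$, let $z(x)$ be the monotone map that transports $u$ to $V$, and set
$$
E(u)=\frac12\int u_x^2\,dx,\qquad N(u)=\int a(z(x))\,dx . \tag{1.3}
$$
Our first step is to show that the translates of $V$ are the only minimizers of $E+N$. The second and main step is an inequality, Lemma 5.1, which takes the place of the exact balance of [SV]. It makes the excess of $E+N$ decay along the rescaled flow. Since $E+N$ is translation invariant and the centre of mass is not conserved, a third step locates the droplet.

**Outline of results.** Sections 2 and 3 contain the basic estimates. The profile and the obstacle problem are studied in Section 4, and convergence is proved in Section 5. Section 6 treats Dirac initial data. Section 7 lists what remains open.

## 2. Preliminary material

The change $u\mapsto\lambda u(x,\lambda^2t)$ only alters the value of $\kappa$. We therefore assume in all proofs that the mass is $M_0$. The letters $C,c$ denote positive constants, which are absolute unless otherwise stated.

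Let
$$
\mathscr K=\Big\{v\in H^1(\mathbb R)\cap L^1(\mathbb R):\ v\ge0,\ \int v=M_0\Big\}.
$$
For $v\in\mathscr K$ we put $m(y)=\int_{-\infty}^yv$ and $\bar m=\min\{m,M_0-m\}$. Integrating $(v^{3/2})_y$ and using the Cauchy–Schwarz inequality, we get
$$
v(y)^3\le\tfrac94\,m(y)\int_{-\infty}^yv_y^2,\qquad v(y)^3\le\tfrac94\,(M_0-m(y))\int_y^\infty v_y^2 . \tag{2.1}
$$
We call $v\in\mathscr K$ *regular* if $v\in C^1(\mathbb R)$, $v$ is smooth in $\{v>0\}$, and
$$
D(v):=\int v^2v_{yyy}^2\,dy=\int S_y^2\,dy<\infty,\qquad S=vv_{yy}-\tfrac12v_y^2 .
$$
Integrals involving $S$ are always taken over $\{v>0\}$. Note that $S=2w^3w_{yy}$ for $w=\sqrt v$.

The next lemma is a version of Bernis' inequalities [B2]. We include a proof because we need pointwise bounds near the zeros of $v$.

**Lemma 2.1.** *Let $v$ be regular and $Q=v_y^2(S^2+v_y^4)/v^2$. Then $\int Q\le CD$ and $E^3\le CD$. Moreover, in $\{v>0\}$,*
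$$
v_y^2+|S|\le C(Dv)^{2/5},\qquad v^{9/5}\le CD^{1/5}\,\bar m . \tag{2.2}
$$

*Proof.* Let $(y_1,y_2)$ be a component of $\{v>0\}$, possibly unbounded. Then $v\to0$ at both ends. The function $F=v_y^3(S+\frac1{10}v_y^2)/v$ satisfies
$$
F_y=\frac{S_yv_y^3}{v}+\frac{v_y^2}{v^2}\Big(3S^2+Sv_y^2+\frac3{20}v_y^4\Big)\ge cQ-CS_y^2 . \tag{2.3}
$$
Hence $F$ has a limit in $(-\infty,+\infty]$ at $y_2$.

Suppose that the limit is $+\infty$. Near $y_2$ we then have $v_y<0$ and $S<-v_y^2/10$, and consequently $|S|^{5/2}/v\to\infty$. Since $w=\sqrt v$ is concave and decreasing there, $y_2$ is finite. Put $\delta=y_2-y$. As $S_y\in L^2$, $S$ has a limit at $y_2$. This limit is zero, for otherwise $v_{yy}\le-c'/\delta$ with $c'>0$, which contradicts $v\in C^1$. Thus $|S|\le(D\delta)^{1/2}$, and therefore $w=o(\delta^{5/8})$. For small $\delta$ it follows that
$$
-w_{yy}=\frac{|S|}{2w^3}\ge w^{-11/5}\ge\delta^{-11/8}.
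$$
Two integrations give $w\ge c\,\delta^{5/8}$, a contradiction.

The limit is therefore finite, and $Q$ is integrable near $y_2$. Since $|F||v_y|/v\le CQ$ and $|v_y|/v$ is not integrable near $y_2$, the limit is zero. By reflection the same holds at $y_1$. Integrating (2.3) and summing over the components, we get $\int Q\le CD$. Hölder's inequality gives $\int v_y^2\le(\int Q)^{1/3}M_0^{2/3}$.

The function $F_1=v_y^5/v$ satisfies $|\partial_yF_1|+|F_1||v_y|/v\le CQ$. It therefore vanishes at the ends of each component, and $|v_y|^5\le CDv$. Integrating $(v^{9/5})_y$ gives the second bound in (2.2).

Finally, fix $y_0$ with $v_0=v(y_0)>0$ and let $\ell=D^{-1/5}v_0^{4/5}$. On $|y-y_0|\le c\ell$ the function $v$ is comparable to $v_0$. By the mean value theorem, $|v_{yy}|\le C(Dv_0)^{1/5}/\ell$ at some point of this interval, and there $|S|\le C(Dv_0)^{2/5}$. The oscillation of $S$ on the interval is at most $C(D\ell)^{1/2}=C(Dv_0)^{2/5}$. ∎

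## 3. Strong solutions and main estimates

**Definition 3.1.** A continuous function $u\ge0$ on $\mathbb R\times(0,\infty)$ is a *strong solution* of (1.1) if

1. $u\in L^\infty_{loc}((0,\infty);H^1\cap L^1)$;
2. $u$ is smooth in $\{u>0\}$, and $u(t)\in C^1(\mathbb R)$ for a.e. $t$;
3. $D(u(\cdot))\in L^1_{loc}(0,\infty)$;
4. $u_t+J_x=0$ in distributions, where $J=f(u)u_{xxx}\mathbf 1_{\{u>0\}}$.

These are properties of the solutions constructed in [BF, BBD, BP]. For the Cauchy problem with compactly supported data see [B1, GO]. We use nothing about the construction.

**Proposition 3.2.** *A strong solution has constant mass, belongs to $C((0,\infty);L^1)$, and satisfies $m_t=-J$. For $0<t_1<t_2$,*
$$
E(u(t_2))+\int_{t_1}^{t_2}\!\!\int(1+\kappa u)S_x^2\,dx\,dt=E(u(t_1)). \tag{3.1}
$$
*If the mass is $M_0$, then $E(u(t))+\int_t^\infty D\le Ct^{-1/2}$.*

*Proof.* The flux $J=(1+\kappa u)uS_x$ is integrable on $\mathbb R\times(t_1,t_2)$. Testing with cut-off functions shows that the mass is constant and that $\int_{|x|>L}u(t)\to0$ as $L\to\infty$, uniformly on $[t_1,t_2]$. The first assertions follow. By (2.1), $u\to0$ as $|x|\to\infty$ with the same uniformity.

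Let $\chi=\chi_0(u/\eta)$, where $\chi_0$ is smooth and nondecreasing, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Since $u$ is smooth on the support of $\chi$,
$$
\frac d{dt}\,\frac12\int\chi u_x^2=-\int J\Big(\chi u_{xxx}+2\chi_uu_xu_{xx}+\frac12\chi_{uu}u_x^3\Big).
$$
The last two terms of the integrand are bounded by $C(1+\kappa u)|S_x|Q^{1/2}\mathbf 1_{\{\eta\le u\le2\eta\}}$. By Lemma 2.1 and dominated convergence, the limit $\eta\to0$ gives (3.1). In particular $\frac d{dt}E\le-D\le-cE^3$, which yields the decay. ∎

We now pass to the variables
$$
v(y,\tau)=R\,u(Ry,t),\qquad R=(6t)^{1/6}=e^\tau,
$$
in which (1.1) becomes
$$
v_\tau=\big(yv-(1+\kappa e^{-\tau}v)\,vS_y\big)_y . \tag{3.2}
$$
We have $E(v)=R^3E(u)$, $D(v)=R^9D(u)$ and $dt=R^6d\tau$. Hence Proposition 3.2 and (2.1) give, for all $\tau\in\mathbb R$,
$$
E(v(\tau))+\|v(\tau)\|_{L^\infty}+\int_\tau^{\tau+1}D(v)\le C . \tag{3.3}
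$$

## 4. Self-similar solutions

From now on a prime denotes $d/dz$. We often use $a'=-z$ and $2a+z^2=1$.

### 4.1. The structure of the profile

By (1.2), $VV''-\frac12V'^2+a$ is constant in $(-1,1)$. If the constant were not zero, $V''$ would have a fixed sign and be nonintegrable near $z=1$, contradicting $V\in C^1$. Therefore
$$
VV''-\tfrac12V'^2=-a . \tag{4.1}
$$
No formula for $V$ is available, so we describe it through
$$
b=V^2,\qquad P=\frac b{a^3},\qquad r=-\frac{ab'}{zb},
$$
with $r$ extended by continuity at $z=0$. By (4.1),
$$
b'=-rzPa^2,\qquad b''=-2a+\tfrac34r^2z^2Pa . \tag{4.2}
$$

**Lemma 4.1.** *In $(-1,1)$ we have*
$$
\frac43\le P\le\frac{40}{3(5+7a)},\qquad Pa\le\frac45,\qquad\frac83\le r\le3 .
$$

*Proof.* The function $w=\sqrt V$ solves $-w''=a/(2w^3)$ with $w(\pm1)=0$. The right-hand side decreases in $w$, so the comparison principle holds. For $\bar w=(\bar P(a)a^3)^{1/4}$ and $\bar r=3+a\bar P_a/\bar P$ one computes
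$$
-4\bar w^3\bar w''=a\bar PB,\qquad B=a\bar r+z^2\big(\bar r-\tfrac14\bar r^2-a\bar r_a\big).
$$
If $\bar P=4/3$, then $B=\frac34+\frac32a\le2/\bar P$, and $\bar w$ is a subsolution. If $\bar P=40/(3(5+7a))$, then $\bar r=3-\eta$ with $\eta=7a/(5+7a)\le7/17$, and
$$
B=a(3-\eta)+z^2\big(\tfrac34+\tfrac32\eta-\tfrac54\eta^2\big)\ge\tfrac34+\big(\tfrac32-\eta\big)a\ge\tfrac34+\tfrac{21}{20}a=2/\bar P .
$$
So $\bar w$ is a supersolution. This proves the bounds on $P$. The bound on $Pa$ follows from $a\le1/2$.

For $k\in\{8/3,3\}$ let $\phi=a^{k/4}$ and $Y=\phi w'-\phi'w$. On $(0,1)$,
$$
Y=\frac{(k-r)z\phi w}{4a},\qquad Y'=\frac{\phi w}{4Pa^2}(Ph-2),\qquad h=k\big(a+(1-\tfrac k4)z^2\big),
$$
and
$$
(\log Ph)'=\frac za\Big(3-r-\frac{(k/2-1)\,a}{a+(1-k/4)z^2}\Big).
$$
Since $|w''|\le Ca^{-5/4}$, we have $|w'|\le Ca^{-1/4}$, so $Y$ vanishes at $1$ as well as at $0$.

Take $k=3$ and a maximal interval where $r>3$. There $Y<0$, with zero boundary values, so $Y'$ is negative at some point and positive at a later one. This is impossible because $Ph$ decreases on the interval. Similarly, for $k=8/3$, on a maximal interval where $r<8/3$ we have $Y>0$ while $Ph$ increases, which is again impossible. ∎

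### 4.2. The obstacle problem

For $v\in\mathscr K$ we define $z=z(y)\in[-1,1]$ and $\theta$ by
$$
\int_{-1}^{z(y)}V=m(y),\qquad\theta=z_y=\frac{v}{V(z)},
$$
with $\theta=0$ where $|z|=1$. The set $\Omega=z(\{v>0\})$ is open and has full measure in $(-1,1)$. On $\Omega$ we use $z$ as independent variable, so that $dz=\theta\,dy$ and $\partial_y=\theta\,\partial_z$. Writing $g=\theta^2$, we have
$$
v=V\theta,\qquad v_y=V'g+\tfrac12Vg' . \tag{4.3}
$$
By Lemma 4.1, $V$ is comparable to $a^{3/2}$ and $\bar m$ to $a^{5/2}$. Thus (2.1) gives
$$
\theta\le CE^{1/3}a^{-2/3}. \tag{4.4}
$$

The functional $N$ may be infinite when $v$ decays slowly. For $0\le\varepsilon\le1/4$ we therefore set $a_\varepsilon=(a-\varepsilon)_+$ and
$$
N_\varepsilon(v)=\int a_\varepsilon(z(y))\,dy,\qquad\mathscr H_\varepsilon(v)=E(v)+N_\varepsilon(v)-\frac43\int_{-1}^1a_\varepsilon\,dz .
$$
These are finite for $\varepsilon>0$, and $\mathscr H_0=E+N-\frac89$.

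**Theorem 4.2.** *For every $v\in\mathscr K$,*
$$
E(v)=\int_\Omega\Big(\frac{bg'^2}{8\theta}+\frac a3\theta^3\Big)dz, \tag{4.5}
$$
$$
\mathscr H_\varepsilon(v)\ge\frac29\int_\Omega b\,|(\theta^{3/2})'|^2\,dz+\int a_\varepsilon(z)(\theta-1)^2\,dy . \tag{4.6}
$$
*In particular $\min_{\mathscr K}(E+N)=8/9$, and the minimizers are the translates of $V$.*

*Proof.* By (4.1) and (4.3),
$$
\frac{v_y^2}{2\theta}=\frac{bg'^2}{8\theta}+\frac a3\theta^3+\frac16(b'\theta^3)'\quad\text{a.e. in }\Omega .
$$
We have $|b'|\theta^3\le Cv^3/\bar m$. This tends to zero at both ends of each component of $\Omega$; at $z=\pm1$ we use (2.1). Integration gives (4.5).

Since $a\ge a_\varepsilon$, $dz=\theta\,dy$ and $\frac13\theta^4-\frac43\theta+1\ge(\theta-1)^2$, we obtain (4.6). Hence $\mathscr H_0(v)=0$ forces $\theta=1$ on $\{|z|<1\}$, so that $v$ is a translate of $V$. Conversely, $E(V)=2/9$ and $N(V)=2/3$. ∎

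To select a translate, fix an even $\omega\in C_c^\infty(-\frac12,\frac12)$ with $\omega\ge0$ and $\int\omega=1$. Define the centre of $v$ by
$$
\xi(v)=\int y\,\omega(z)\,\theta\,dy .
$$

**Lemma 4.3.** *There is an absolute constant $h_0>0$ such that, if $\mathscr H:=\mathscr H_\varepsilon(v)\le h_0$, then*
$$
\|v-V(\cdot-\xi(v))\|_{L^1}\le C(\varepsilon+\mathscr H^{1/2}). \tag{4.7}
$$
*If in addition $v$ is regular, then*
$$
\Big|\int\omega(z)\,\theta S_y\,dy\Big|\le C\mathscr H^{1/2}(1+D^{1/2}). \tag{4.8}
$$

*Proof.* The function $\theta^{3/2}$ vanishes at the endpoints of the components of $\Omega$ that lie in $(-1,1)$. Its extension by zero thus belongs to $H^1_{loc}(-1,1)$. On $I=[-\frac12,\frac12]$ we have $a_\varepsilon\ge1/8$. By (4.6), the oscillation of $\theta^{3/2}$ on $I$ is at most $C\mathscr H^{1/2}$, and $\int_I(\theta-1)^2\theta^{-1}dz\le8\mathscr H$. For small $h_0$ it follows that $\frac12\le\theta\le2$ on $I$ and
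$$
\|\theta-1\|_{H^1(I)}\le C\mathscr H^{1/2}. \tag{4.9}
$$
In particular, the point $y_0$ where $z=0$ satisfies $|y_0-\xi(v)|\le C\mathscr H^{1/2}$.

Let $V_\varepsilon=(V-\ell)_+$, where $\ell\le C\varepsilon$ is the value of $V$ at the points where $a=\varepsilon$. Since $|V'|\le C|a'|$, we have $V_\varepsilon\le Ca_\varepsilon$. For $0<\zeta<1$ let $y(\zeta)=\min\{y:z(y)\ge\zeta\}$, so that $y(\zeta)-y_0-\zeta=\int_{y_0}^{y(\zeta)}(1-\theta)\,dy$. The layer cake formula and Fubini's theorem give
$$
\int_{y_0}^\infty|V_\varepsilon(z(y))-V_\varepsilon(y-y_0)|\,dy=\int_0^1|V_\varepsilon'(\zeta)|\,|y(\zeta)-y_0-\zeta|\,d\zeta\le\int_{y_0}^\infty V_\varepsilon(z)|\theta-1|\,dy .
$$
The same holds to the left of $y_0$. As $v=V(z)\theta$,
$$
\|v-V(\cdot-y_0)\|_{L^1}\le2\|V-V_\varepsilon\|_{L^1}+2\int V_\varepsilon(z)|\theta-1|\,dy\le C\varepsilon+C(N_\varepsilon\mathscr H)^{1/2}.
$$
Since $N_\varepsilon\le h_0+\frac89$, this proves (4.7).

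For regular $v$, differentiating (4.3) and using (4.1), we find
$$
S=-ag^2+\tfrac12g(bg')'-\tfrac18bg'^2 . \tag{4.10}
$$
The integral in (4.8) equals $\int\omega(\theta-1)S'dz-\int\omega'S\,dz$. Since $\int\omega'a\,dz=0$,
$$
\int\omega'S\,dz=\int\Big(\omega'a(1-g^2)-\tfrac12\omega''bgg'-\tfrac58\omega'bg'^2\Big)dz .
$$
Now (4.8) follows from (4.9) and $D=\int_\Omega\theta S'^2dz$. ∎

## 5. Long time analysis

### 5.1. Refined energy estimate

Along a solution of (3.2) we have $V(z)z_\tau=m_\tau$, that is,
$$
z_\tau=\theta\big(y-(1+\kappa e^{-\tau}v)S_y\big). \tag{5.1}
$$
The growth of $N$ is therefore governed by
$$
L(v):=\int z\,\theta S_y\,dy=\int_\Omega z\,\theta S'dz ,
$$
which is finite for regular $v$ by (4.4). The following inequality balances it against the energy and its dissipation.

**Lemma 5.1.** *Every regular $v\in\mathscr K$ satisfies*
$$
D(v)-L(v)\ge4E(v)-\frac89 . \tag{5.2}
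$$

Both sides vanish for $v=V$. We first derive the estimate for the flow and then prove the lemma.

**Proposition 5.2.** *Let $v$ be a rescaled strong solution. For $0<\varepsilon\le1/4$ and $\tau_0<\tau$,*
$$
\mathscr H_\varepsilon(v(\tau))\le e^{\tau_0-\tau}\mathscr H_\varepsilon(v(\tau_0))+C\varepsilon^{1/6}+C\kappa(1+\tau-\tau_0)e^{-\tau}. \tag{5.3}
$$

*Proof.* The integrand of $N_\varepsilon$ is a Lipschitz function of $m$, and its support is bounded locally uniformly in time. So the chain rule applies, and (3.1) and (5.1) give
$$
\frac{dE}{d\tau}\le3E-D,\qquad\frac{dN_\varepsilon}{d\tau}=-N_\varepsilon+\int_{\{a>\varepsilon\}}(1+\kappa e^{-\tau}v)\,z\,\theta S_y\,dy .
$$
By (3.3) and (4.4), $\int\theta^2dy\le C$ and $\int_{\{a\le\varepsilon\}}\theta^2dy\le C\varepsilon^{1/3}$. The integral in the derivative of $N_\varepsilon$ thus differs from $L$ by at most $C(\varepsilon^{1/6}+\kappa e^{-\tau})D^{1/2}$. Adding the two derivatives and using (5.2), we get
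$$
\frac d{d\tau}\mathscr H_\varepsilon+\mathscr H_\varepsilon\le C(\varepsilon^{1/6}+\kappa e^{-\tau})(1+D^{1/2}).
$$
We integrate this, using (3.3) on intervals of unit length. ∎

*Proof of Lemma 5.1.* By (4.5), we have to show that $\int_\Omega\mathscr I\,dz\ge0$, where
$$
\mathscr I=\theta S'(S'-z)-\frac{bg'^2}{2\theta}-\frac43a(\theta^3-1)\in L^1(\Omega).
$$
We integrate by parts until the integrand is nonnegative, in the spirit of the algebraic method of Jüngel and Matthes [JM]. Put
$$
\sigma=S+a,\qquad T=zg-\tfrac34ag',\qquad\psi=\tfrac1{32}(ab'+6zb),\qquad\mu=\tfrac12Pa+\tfrac9{64},
$$
$$
G=\tfrac13g^3-g+\tfrac23,\qquad K=\tfrac16(\theta-1)^2(2\theta+1),\qquad W=(1-\theta^3)_+ .
$$

**Step 1. Boundary terms.** We write $\simeq$ and $\succeq$ for equalities and inequalities that hold a.e. in $\Omega$ up to the derivative of a linear combination $\mathscr F$ of
$$
\sigma T,\quad a^2(g^2-1)g',\quad bg^2g',\quad abg'^3,\quad\psi gg'^2,\quad\mu a^2\theta Wg',\quad zaG,\quad zaK,\quad zaW^2 .
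$$
We claim that it suffices to prove $\mathscr I\succeq0$.

By (2.2) we have $v\le C_va^{25/18}$, with $C_v$ depending on $v$. Then (2.2) and (4.3) give
$$
1+g+a|g'|\le C_va^{-2/9},\qquad|\sigma|\le C_va^{5/9}.
$$
Each function in the list is therefore $O(a^{1/3})$. At an endpoint of a component of $\Omega$ lying in $(-1,1)$, the functions $g$, $g'$ and $S$ tend to zero, again by (2.2). There the first six functions in the list vanish, while $G$, $K$ and $W$ tend to fixed constants.

Hence, for a suitable constant $k$, the function $\mathscr F-kza$ vanishes at both ends of every component. If $\mathscr I\ge\mathscr F'$, we integrate over each component and sum, obtaining $\int_\Omega\mathscr I\ge k\int_{-1}^1(za)'dz=0$.

**Step 2. Removing the third derivative.** Since $S'=\sigma'+z$, completing the square gives
$$
\theta S'(S'-z)\ge T\sigma'-\frac{(T-z\theta)^2}{4\theta}\simeq-\sigma T'-\frac{(T-z\theta)^2}{4\theta}.
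$$
Using $(\theta-1)g'=2K'$ and $(za)'=a-z^2$, we find
$$
\frac{(T-z\theta)^2}{4\theta}\simeq\tfrac14z^2\theta(\theta-1)^2+\tfrac34(a-z^2)K+\frac9{64}\frac{a^2g'^2}\theta .
$$

**Step 3. The term $-\sigma T'$.** We have $-T'=\frac34ag''-\frac74zg'-g$. By (4.10), $\sigma=a(1-g^2)+\sigma_1$ with $\sigma_1=\frac12g(bg')'-\frac18bg'^2$. Since $G'=(g^2-1)g'$,
$$
-a(1-g^2)T'\simeq a(g^3-g)-\tfrac14(a-z^2)G+\tfrac32a^2gg'^2 .
$$
The relations $g^2(bg')'\simeq-2bgg'^2$ and $3abg'^2g''\simeq-(ab)'g'^3$ give
$$
-\sigma_1T'\simeq\tfrac38abgg''^2+\big(\tfrac38ab'-\tfrac78zb\big)gg'g''+\big(\tfrac98b-\tfrac78zb'\big)gg'^2+\psi g'^3 .
$$
Replacing $\psi g'^3$ by $-2\psi gg'g''-\psi'gg'^2$, we arrive at
$$
-\sigma_1T'\simeq\tfrac38abgg''^2+\tfrac5{16}(ab'-4zb)gg'g''+\big(\tfrac{15}{16}b-\tfrac{33}{32}zb'-\tfrac1{32}ab''\big)gg'^2 .
$$
Now set $X_1=a\theta g'$ and $X_2=a^2\theta g''$. Collecting all terms and using (4.2), we get
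$$
\mathscr I\succeq\tfrac38PX_2^2-\tfrac5{16}(r+4)zPX_1X_2+qX_1^2-\frac{\mu a^2g'^2}\theta+Z, \tag{5.4}
$$
where
$$
q=\tfrac{25}{16}+\tfrac{15}{16}Pa+Pz^2\big(\tfrac{33}{32}r-\tfrac3{128}r^2\big),
$$
$$
Z=a\big[g^3-g-\tfrac43(\theta^3-1)\big]-(a-z^2)\big(\tfrac14G+\tfrac34K\big)-\tfrac14z^2\theta(\theta-1)^2 .
$$
The square bracket equals $(1-\theta^3)^2+2K$, and $G=\frac13(1-\theta^3)^2+2K$. Hence
$$
Z=a\big[\tfrac{11}{12}(1-\theta^3)^2+\tfrac34K\big]+z^2\big[\tfrac1{12}(1-\theta^3)^2+\tfrac12K+\tfrac18(\theta-1)^2\big].
$$
For $\theta\le1$ we have $1+\theta+\theta^2\le1+2\theta\le3$. Thus $K\ge W^2/18$ and $(\theta-1)^2\ge W^2/9$ for all $\theta\ge0$, and
$$
Z\ge\big(\tfrac{23}{24}a+\tfrac18z^2\big)W^2 .
$$

**Step 4. Reduction to a quadratic form.** On $\{\theta<1\}$ we have
$$
(2\mu a^2\theta Wg')'=2\mu WX_2-z\big(rPa+\tfrac9{16}\big)WX_1+\frac{\mu a^2g'^2}\theta-4\mu X_1^2,
$$
$$
\big(\tfrac1{15}zaW^2\big)'=\tfrac1{15}(a-z^2)W^2-\tfrac15zWX_1 .
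$$
On $\{\theta\ge1\}$ both derivatives vanish a.e., $W=0$, and $a^2g'^2/\theta\le X_1^2$. Adding the two derivatives to (5.4), we obtain on both sets
$$
\begin{aligned}
\mathscr I\succeq{}&\tfrac38PX_2^2+\big[2\mu W-\tfrac5{16}(r+4)zPX_1\big]X_2+(q-4\mu)X_1^2\\
&-z\big(rPa+\tfrac9{16}+\tfrac15\big)WX_1+\big(\tfrac{41}{40}a+\tfrac7{120}z^2\big)W^2 .
\end{aligned}
$$
The minimum of the right-hand side over $X_2$ is $\alpha X_1^2+\beta WX_1+\gamma W^2$, where
$$
\begin{aligned}
\alpha&=1-\tfrac{17}{16}Pa-\tfrac1{192}(17r^2-98r+200)Pz^2,\\
\beta&=z\Big(\frac{20-7r}{12}Pa+\frac{15r-12}{128}-\frac15\Big),\\
\gamma&=\big(\tfrac{13}{20}-\tfrac23Pa\big)a+\tfrac7{120}z^2-\frac{27}{512P}.
\end{aligned}
$$
We estimate these coefficients with Lemma 4.1. Since $17r^2-98r+200\le60$ on $[\frac83,3]$,
$$
\alpha\ge1-\tfrac1{16}P(5+7a)\ge\tfrac16 .
$$
The bracket in $\beta$ is affine in $r$ and in $Pa$ separately. At the corners of $[\frac83,3]\times[0,\frac45]$ it takes the values $\frac3{160}$, $\frac{31}{288}$, $\frac{37}{640}$ and $-\frac{17}{1920}$. Therefore $|\beta|\le\frac{11}{100}$. Finally,
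$$
\gamma\ge\tfrac7{120}(2a+z^2)-\tfrac{81}{2048}\ge\tfrac7{120}-\tfrac1{25}=\tfrac{11}{600}.
$$
Thus $4\alpha\gamma\ge\frac{11}{900}>\frac{121}{10000}\ge\beta^2$, and $\mathscr I\succeq0$. ∎

### 5.2. Asymptotic behaviour

We can now prove the main result.

**Theorem 5.3.** *Let $\kappa\ge0$, and let $u$ be a strong solution of (1.1) with mass $M>0$. Then, as $t\to\infty$,*
$$
\|u(t)-U_M(t)\|_{L^1}+t^{1/6}\|u(t)-U_M(t)\|_{L^\infty}+t^{1/4}\|\partial_x(u-U_M)(t)\|_{L^2}\to0 . \tag{5.5}
$$
*Suppose in addition that $E(u(t))$ stays bounded and $u(t)\to u_0$ in $L^1$ as $t\to0$, where $\int|x|^ku_0<\infty$ for some $k>5/2$. Then, with $C_u$ depending on the solution,*
$$
\|u(t)-U_M(t)\|_{L^1}\le C_u\,t^{-1/12}(1+\kappa\log t)^{1/2}\qquad\text{for }t\ge1 . \tag{5.6}
$$

*Proof.* By Proposition 5.2,
$$
\limsup_{\tau\to\infty}\mathscr H_\varepsilon(v(\tau))\le C\varepsilon^{1/6}. \tag{5.7}
$$
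For small $\varepsilon>0$, Lemma 4.3 therefore applies at all large times.

An integration by parts gives $\xi(v)=\int\big(\mathbf 1_{\{y>0\}}-\int_{-1}^{z(y)}\omega\big)dy$. By (5.1), the function $\xi(\tau)=\xi(v(\tau))$ satisfies
$$
\frac{d\xi}{d\tau}+\xi=\int\omega(z)(1+\kappa e^{-\tau}v)\,\theta S_y\,dy .
$$
From (4.8), (4.4) and (3.3) we deduce, for a.e. large $\tau$,
$$
\Big|\frac{d\xi}{d\tau}+\xi\Big|\le C\big(\mathscr H_\varepsilon^{1/2}+\kappa e^{-\tau}\big)(1+D^{1/2}). \tag{5.8}
$$
By (3.3) and (5.7), $\limsup|\xi(\tau)|\le C\varepsilon^{1/12}$. Then (4.7) gives $\limsup\|v(\tau)-V\|_{L^1}\le C\varepsilon^{1/12}$. As $\varepsilon$ is arbitrary, $v(\tau)\to V$ in $L^1$, and weakly in $H^1$ by (3.3).

Fatou's lemma gives $\liminf N_\varepsilon(v(\tau))\ge N_\varepsilon(V)=\int a_\varepsilon\,dz$. Inserting this in (5.7) and letting $\varepsilon\to0$, we get $\limsup E(v(\tau))\le2/9=E(V)$. The convergence is thus strong in $H^1$, hence uniform. In the original variables this is (5.5).

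Under the additional assumptions, $N(u_0)\le C\int\bar m^{2/5}dx<\infty$, because $\bar m=O(|x|^{-k})$ for $u_0$. In the original variables,
$$
\frac d{dt}N_\varepsilon(u)=\int_{\{a>\varepsilon\}}(1+\kappa u)\,z\,\theta S_x\,dx\le C_uD(u)^{1/2}
$$
by (2.1) and (4.4), uniformly in $\varepsilon$. By (3.1), $D(u)$ is integrable near $t=0$. Hence $N(u(t))<\infty$ for all $t$. We may now let $\varepsilon\to0$ in (5.3) with $\tau_0=0$, which gives
$$
\mathscr H_0(v(\tau))\le C_u(1+\kappa\tau)e^{-\tau}.
$$
Using (5.8) and (4.7) with $\varepsilon=0$, we conclude that
$$
|\xi(\tau)|+\|v(\tau)-V\|_{L^1}\le C_u(1+\kappa\tau)^{1/2}e^{-\tau/2}.
$$
Since $e^\tau=(6t)^{1/6}$, this is (5.6). ∎

## 6. An application to Dirac initial data

For linear mobility, uniqueness of the solution starting from a point mass was proved in [MMT]. Our estimate gives the corresponding result for $f(u)=u^2$.

**Theorem 6.1.** *Let $\kappa=0$. If $u$ is a strong solution of mass $M>0$ and $u(t)\rightharpoonup M\delta_0$ as $t\to0$, then $u=U_M$.*

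*Proof.* Fix $\varepsilon>0$. As $t_0\to0$, the interval where $a(z(x,t_0))>\varepsilon$ shrinks to the origin, so $N_\varepsilon(u(t_0))\to0$. By (3.3),
$$
e^{\tau_0}\mathscr H_\varepsilon(v(\tau_0))\le Ce^{\tau_0}+N_\varepsilon(u(t_0))\to0 .
$$
Letting $\tau_0\to-\infty$ and then $\varepsilon\to0$ in (5.3), we find $\mathscr H_0(v(\tau))=0$ for every $\tau$. By Lemma 4.3, $v(\tau)=V(\cdot-\xi(\tau))$. Estimate (5.8) now holds for a.e. $\tau\in\mathbb R$ with $\varepsilon=0$, and shows that $e^\tau\xi(\tau)$ is a constant $x_0$. Thus $u(x,t)=U(x-x_0,t)$, and the initial condition forces $x_0=0$. ∎

## 7. Open problems

- **Other exponents.** Convergence for $f(u)=u^n$, $n\ne1,2$, is not proved here. The functional $N$ can be built from the stress of any of the profiles in [BPW], but our proof of Lemma 5.1 is specific to $n=2$.
- **Optimal rate.** Translates of $U_M$ converge at the rate $t^{-1/6}$ in $L^1$. We expect this to be the true rate for compactly supported data, so (5.6) is probably not optimal.
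- **Higher dimensions and nonlocal pressure.** Our change of variables is one-dimensional, and the stress $S$ is local. It would be interesting to find a substitute for $N$ in the plane, or for the equation of [SV] with nonlinear mobility.

## References

[BBD] E. Beretta, M. Bertsch, R. Dal Passo. *Nonnegative solutions of a fourth-order nonlinear degenerate parabolic equation.* Arch. Rational Mech. Anal. 129 (1995), 175–200.

[B1] F. Bernis. *Finite speed of propagation for thin viscous flows when $2\le n<3$.* C. R. Acad. Sci. Paris Sér. I 322 (1996), 1169–1174.

[B2] F. Bernis. *Integral inequalities with applications to nonlinear degenerate parabolic equations.* In Nonlinear Problems in Applied Mathematics, SIAM (1996), 57–65.

[BF] F. Bernis, A. Friedman. *Higher order nonlinear degenerate parabolic equations.* J. Differential Equations 83 (1990), 179–206.

[BPW] F. Bernis, L. A. Peletier, S. M. Williams. *Source type solutions of a fourth order nonlinear degenerate parabolic equation.* Nonlinear Anal. 18 (1992), 217–234.

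[BW] A. J. Bernoff, T. P. Witelski. *Linear stability of source-type similarity solutions of the thin film equation.* Appl. Math. Lett. 15 (2002), 599–606.

[BP] A. L. Bertozzi, M. Pugh. *The lubrication approximation for thin viscous films: regularity and long-time behavior of weak solutions.* Comm. Pure Appl. Math. 49 (1996), 85–123.

[CU] E. A. Carlen, S. Ulusoy. *Asymptotic equipartition and long time behavior of solutions of a thin-film equation.* J. Differential Equations 241 (2007), 279–292.

[CT] J. A. Carrillo, G. Toscani. *Long-time asymptotics for strong solutions of the thin film equation.* Comm. Math. Phys. 225 (2002), 551–571.

[Fi] J. Fischer. *Optimal lower bounds on asymptotic support propagation rates for the thin-film equation.* J. Differential Equations 255 (2013), 3127–3149.

[GGKO] L. Giacomelli, M. V. Gnann, H. Knüpfer, F. Otto. *Well-posedness for the Navier-slip thin-film equation in the case of complete wetting.* J. Differential Equations 257 (2014), 15–81.

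[GO] L. Giacomelli, F. Otto. *Droplet spreading: intermediate scaling law by PDE methods.* Comm. Pure Appl. Math. 55 (2002), 217–254.

[Gn] M. V. Gnann. *Well-posedness and self-similar asymptotics for a thin-film equation.* SIAM J. Math. Anal. 47 (2015), 2868–2902.

[GI] M. V. Gnann, S. Ibrahim. *Well-posedness and stability of the self-similar profile for a thin-film equation with gravity.* arXiv:2602.16549 (2026).

[JM] A. Jüngel, D. Matthes. *An algorithmic construction of entropies in higher-order nonlinear PDEs.* Nonlinearity 19 (2006), 633–659.

[MMT] M. Majdoub, N. Masmoudi, S. Tayachi. *Uniqueness for the thin-film equation with a Dirac mass as initial data.* Proc. Amer. Math. Soc. 146 (2018), 2623–2635.

[MMS] D. Matthes, R. J. McCann, G. Savaré. *A family of nonlinear fourth order equations of gradient flow type.* Comm. Partial Differential Equations 34 (2009), 1352–1397.

[SV] A. Segatti, J. L. Vázquez. *On a fractional thin film equation.* arXiv preprint (2019).

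[Se] C. Seis. *The thin-film equation close to self-similarity.* Anal. PDE 11 (2018), 1303–1342.

*Mathematics Subject Classification.* 35B40, 35K65, 35K25, 35C06, 76A20.

*Keywords and phrases.* Thin film equation, Navier slip, self-similar solutions, obstacle problem, Lyapunov functional.
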